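\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,tikz}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{gap}{Gap theorem}
\newtheorem*{exi}{Existence theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ko}{\mathcal O}
\newcommand{\ke}{\mathcal E}
\newcommand{\ki}{\mathcal I}
\newcommand{\IP}{\mathbb P}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IC}{\mathbb C}

\title{Geography of Gorenstein minimal threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which pairs $(K_X^3,\chi(\omega_X))$ occur for smooth, or Gorenstein, minimal threefolds of general type, apart from finitely many pairs and a strip of sublinear width along the Miyaoka--Yau line.

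The answer is not given by inequalities alone: in the whole sector between the Noether line and the line $K_X^3=2\chi(\omega_X)-4$ the number $\chi(\omega_X)$ has to be divisible by three.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Geography asks for which Hilbert polynomials a moduli space of varieties of general type is non-empty. In dimension two the answer is almost complete. Sommese \cite{Som} realised all rational slopes between the Noether line and the Bogomolov--Miyaoka--Yau line, and Persson \cite{Per} and Z.~Chen \cite{ZChen} realised almost all lattice points. Liu and Rollenske \cite{LR} obtained the corresponding picture for Gorenstein stable surfaces. In both cases two linear inequalities cut out a sector, which is then filled with examples.

Here we treat the problem in dimension three. For a Gorenstein minimal threefold $X$ of general type put
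\[a=K_X^3,\qquad b=\chi(\omega_X)=-\chi(\ko_X).\]
By Riemann--Roch,
\[\chi(mK_X)=\tfrac1{12}m(m-1)(2m-1)\,a+(2m-1)\,b,\]
so the pair $(a,b)$ is equivalent to the Hilbert polynomial. The following restrictions are known.
\begin{description}
\item[Parity] $a$ is even, as one sees by taking $m=2$.
\item[Miyaoka--Yau inequality] $a\le 64b$, see \cite{GKPT}.
\item[Noether inequality] $a\ge\frac43b-2$. This is due to Hu \cite{Hu}; for the version with $p_g$ see \cite{CCZ,CC,CCJ}. Kobayashi's examples \cite{Kob} show that it is sharp.
\end{description}
It turns out that this list is incomplete.

\begin{gap}[Theorem \ref{thm: gap}]
If a Gorenstein minimal threefold of general type satisfies $K_X^3<2\chi(\omega_X)-4$, then $\chi(\omega_X)$ is divisible by $3$.
\end{gap}

Thus a positive proportion of the pairs allowed by the three conditions above never occurs. Call a pair of integers $(a,b)$ \emph{admissible} if $a$ is even, $0<a\le64b$, and
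\[a\ge 2b-4\qquad\text{or}\qquad \bigl(\,3\mid b\ \text{ and }\ a\ge\tfrac43b-2\,\bigr).\]
The invariants of every Gorenstein minimal threefold of general type are admissible. Asymptotically there is no further restriction.

\begin{exi}[Theorem \ref{thm: existence}]
There are constants $\delta>0$ and $b_0$ with the following property. If $(a,b)$ is admissible and
\[a\le 3b-4\qquad\text{or}\qquad\bigl(\,b\ge b_0\ \text{ and }\ a\le 64b-b^{1-\delta}\,\bigr),\]
then there is a smooth minimal threefold of general type with $K_X^3=a$ and $\chi(\omega_X)=b$.
\end{exi}

In particular, for every $\lambda<64$ and with finitely many exceptions, a pair with $a\le\lambda b$ occurs if and only if it is admissible. Below the line $a=3b-4$ there are no exceptions (Figure~\ref{fig}). We also obtain the three-dimensional version of Sommese's theorem, and the asymptotic geography of threefolds of maximal Albanese dimension (Section~\ref{sect: consequences}). We do not decide the pairs in the remaining strip along $a=64b$, and we do not compute $\delta$ and $b_0$. The Chern number $c_3$, which does not enter the Hilbert polynomial, is not considered.

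\begin{figure}[ht]
\scriptsize
\begin{tikzpicture}[xscale=.38,yscale=.11]
\draw[->] (0,0)--(25,0) node[below]{$b$};
\draw[->] (0,0)--(0,55) node[left]{$a$};
\draw (1.5,0)--(24,30) node[right]{\ Noether};
\draw (2,0)--(24,44) node[right]{\ $a=2b-4$};
\draw[dashed] (2,2)--(18,50) node[above]{$a=3b-4$};
\draw (0,0)--(.78,50) node[above right]{Miyaoka--Yau};
\foreach \x in {2,...,24}{\foreach \y in {2,4,...,50}{
\pgfmathtruncatemacro{\ok}{(\y<=3*\x-4) && ((\y>=2*\x-4) || ((mod(\x,3)==0) && (3*\y>=4*\x-6)))}
\ifnum\ok=1 \node[circle,fill,inner sep=.7pt] at (\x,\y){};\fi}}
\end{tikzpicture}
\caption{The dots are exactly the pairs with $a\le 3b-4$ that occur.}\label{fig}
\end{figure}

Let us compare this with earlier work. The geography of threefolds was initiated by Hunt \cite{Hunt} and continued in \cite{Liu,Chang,Tor,GM}, among others. These papers study the distribution of \emph{ratios} of Chern numbers. Near the Noether line, the special role of pencils of surfaces with $K^2=1$ and $p_g=2$ is well known \cite{MChen,CCZ,CCJ,HZ}. Coughlan and Pignatelli \cite{CP} computed the invariants of those fibrations all of whose fibres are hypersurfaces in $\IP(1,1,2,5)$. On the Noether line itself the divisibility of $b$ is automatic. The new point is that it persists up to slope~$2$.

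For the gap theorem we show that, possibly after an \'etale cover, $X$ has a Gorenstein model fibred in surfaces with $K^2=1$. All fibres of such a model are integral. In the relevant case the base scheme of the relative canonical system is then a section, and adjunction on this section produces the factor $3$.

For the existence theorem we use explicit fibrations for small slopes and double covers of abelian covers of a ball quotient for large slopes. Three ideas come from the surface case: varying the genus of the base curve \cite{Som}, adjusting the invariants by singular points of the branch divisor \cite{Per}, and rescaling line bundles by multiplication maps of the Albanese variety \cite{Par}.

\subsection{Notations and conventions}
All varieties are projective over $\IC$.
\begin{itemize}
\item A minimal threefold is irreducible, has $\IQ$-factorial terminal singularities, and has nef and big canonical class. If it is Gorenstein, then its singularities are isolated hypersurface singularities \cite[Cor.~5.38]{KM} and every Weil divisor is Cartier \cite[Lem.~5.1]{Kaw}. Its canonical model $X_{\rm can}$ is then Gorenstein as well.
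\item We write $p_g=h^0(\omega_X)$ and $q=h^1(\ko_X)$, so that $b\le p_g+q-1$.
\item Numerical equivalence is denoted by $\equiv$. We often omit pullbacks from the notation.
\end{itemize}

\section{Preliminaries}

\subsection{Canonical fibrations}
\begin{defin}
A \emph{canonical fibration} is a morphism $f\colon X\to B$ with connected fibres onto a smooth curve, where $X$ is a threefold with Gorenstein canonical singularities and $K_X$ is $f$-ample. We denote by $g$ the genus of $B$ and by $F$ a general fibre, and we put
\[L=K_{X/B},\qquad \ke=f_*\omega_{X/B},\qquad e=\deg\ke.\]
\end{defin}
The sheaves $f_*\omega_{X/B}^{\otimes m}$ are nef \cite{Vie}, so $L$ is nef. The sheaves $R^if_*\omega_{X/B}$ are locally free of non-negative degree and $R^2f_*\omega_{X/B}=\ko_B$ \cite{Kol}. Since they are all locally free, they commute with base change. With $a=K_X^3$ and $b=\chi(\omega_X)$ we have
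\begin{equation}\label{eq: relative}
a=L^3+6(g-1)K_F^2,\qquad b=e-\deg R^1f_*\omega_{X/B}+(g-1)\chi(\ko_F).
\end{equation}

We will also use the formula $\chi(N)=\chi(\ko_S)+\frac12N(N-K_S)$ for a line bundle $N$ on a possibly non-normal Gorenstein surface $S$. It holds because $\chi(N)$ is a quadratic function of $N$ with leading term $\frac12N^2$ which is invariant under $N\mapsto K_S-N$.

\begin{lem}\label{lem: lines}
If the canonical model $F$ of a surface of general type is covered by irreducible curves $C$ with $K_FC=1$, then $K_F^2=1$.
\end{lem}
\begin{proof}
On the minimal resolution the strict transform of a general $C$ has non-negative self-intersection, which is odd by adjunction. The Hodge index theorem gives $K_F^2\le1$.
\end{proof}

\subsection{A slope inequality}
The following is an instance of Xiao's method \cite{Xiao}, adapted to threefolds by Ohno \cite{Ohno}; compare also \cite{HZ}. We include a proof for completeness.

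\begin{lem}\label{lem: slope}
A canonical fibration with $K_F^2\ge2$ satisfies $L^3\ge2e$. If moreover $g\ge1$, then $a\ge2b$.
\end{lem}
\begin{proof}
The second claim follows from the first and \eqref{eq: relative}, because $\chi(\ko_F)\le\frac12K_F^2+3\le3K_F^2$. For the first we may assume $\ke\ne0$.

Let $\ke_1\subset\dots\subset\ke_l=\ke$ be the Harder--Narasimhan filtration. Let $r_i$ be the rank of $\ke_i$, let $\mu_1>\dots>\mu_l\ge0$ be the slopes of the graded pieces, and put $\mu_{l+1}=0$. On a suitable resolution of $X$ the image of $f^*\ke_i\to L$ is a line bundle $M_i$. Put $M_{l+1}=L$. The classes $N_i=M_i-\mu_iF$ are nef and $M_{i+1}-M_i$ is effective. With $P_i=M_i|_F$ we get
\[N_{i+1}N_jN_k\ge N_iN_jN_k+(\mu_i-\mu_{i+1})P_jP_k.\]
Let $s\le l+1$ be the first index with $P_s^2>0$. Starting from $N_1^2N_s\ge0$ and raising one index at a time we find
\[L^3\ge\sum_{i<s}(\mu_i-\mu_{i+1})\,P_s(P_i+P_{i+1})+\sum_{s\le i\le l}(\mu_i-\mu_{i+1})\,3P_i^2.\]
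As $e=\sum r_i(\mu_i-\mu_{i+1})$, it suffices to bound the $i$-th coefficient below by $2r_i$.

If $s\le i\le l$, then $r_i\ge3$, and Clifford's theorem on a general member of $|P_i|$ gives $P_i^2\ge2r_i-4$. Hence $3P_i^2\ge2r_i$. In particular $P_s^2\ge2$; for $s=l+1$ this is our hypothesis.

If $i<s$ and $r_i\geq 2$, then $P_i$ is a sum of at least $r_i-1$ members $C$ of a pencil. We have $P_sC\ge2$: for $s\le l$ because $|P_s|$ is free and $C$ is not rational, and for $s=l+1$ by Lemma~\ref{lem: lines}. Thus $P_sP_i\ge2r_i-2$ and $P_sP_{i+1}\ge2$ for all $i<s$.
\end{proof}

\section{Fibrations in surfaces with $K^2=1$}
A minimal surface of general type with $K^2=1$ has $q=0$ and $p_g\le2$ \cite{Bom}. If such surfaces are the fibres of a canonical fibration, the degenerate fibres contribute no correction terms to the invariants, as the following result shows.

\begin{prop}\label{prop: degree one}
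Let $f\colon X\to B$ be a canonical fibration with $K_F^2=1$.
\begin{enumerate}
\item If $p_g(F)=2$, then $e=3d$ for an integer $d$, and
\[a=4d+6(g-1),\qquad b=3d+3(g-1).\]
\item If $p_g(F)=1$, then $a=2e+6(g-1)$ and $b=e+2(g-1)$.
\item If $p_g(F)=0$, then $a\ge6b$.
\end{enumerate}
\end{prop}
\begin{proof}
We have $R^1f_*\omega_{X/B}=0$. So (3) is immediate from \eqref{eq: relative}, and in the other cases we have to compute $L^3$.

Every fibre $F_t$ is Cohen--Macaulay and has degree one with respect to the ample Cartier divisor $L|_{F_t}$. It is therefore integral. For the same reason every non-zero section of $L|_{F_t}$ vanishes on an integral curve. By base change and duality, $h^0(L|_{F_t})=p_g(F)$ and $h^1(\ko_{F_t})=0$ for all $t$.

(1) Let $\Gamma$ be the zero scheme of the natural section of the rank two bundle $f^*\ke^\vee\otimes L$. Two independent sections of $L|_{F_t}$ define distinct integral curves, so $\Gamma\cap F_t$ has length $L^2F_t=1$ for every $t$. Hence $\Gamma\to B$ is a surjective closed immersion, that is, an isomorphism. The normal bundle of $\Gamma$ is $(f^*\ke^\vee\otimes L)|_\Gamma$. With $d=L\Gamma$, adjunction gives
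\[0=\deg\omega_{\Gamma/B}=d+(2d-e).\]
Moreover $\Gamma\equiv c_2(f^*\ke^\vee\otimes L)\equiv L^2-eLF$, so $L^3=d+e=4d$.

(2) The map $f^*\ke\to L$ vanishes on a Cartier divisor $Z\equiv L-eF$, which is flat over $B$. Its relative canonical class is $\omega\equiv(2L-eF)|_Z$, and the fibres $Z_t$ are integral Gorenstein curves of arithmetic genus two. Let $\lambda$ be the degree of the rank two bundle $\mathcal V=f_*\omega_{Z/B}$, so that $\chi(\ko_Z)=\lambda+g-1$. We compute $\omega^2$ in two ways.

The dualising sheaf of an integral Gorenstein curve of positive genus is globally generated. So $f^*\mathcal V\to\omega_{Z/B}$ is surjective, and
\[0=c_2(f^*\mathcal V)=\omega(\lambda F-\omega)=2\lambda-\omega^2.\]
On the other hand, the sequence $0\to\ko_{F_t}\to L|_{F_t}\to L|_{Z_t}\to0$ shows that $h^0(L|_{Z_t})=0$. Since $\chi(L|_{Z_t})=0$, all direct images of $L|_Z$ vanish. Riemann--Roch for $L|_Z\equiv\frac12(\omega+eF)$ now reads
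\[0=\chi(L|_Z)=\lambda-\tfrac18\omega^2.\]
Consequently $0=\omega^2=(2L-eF)^2(L-eF)=4L^3-8e$.
\end{proof}

\begin{cor}\label{cor: degree one}
If a canonical fibration with $K_F^2=1$ satisfies $0<a<2b-4$, then $3\mid b$ and $a=\frac43b+2(g-1)$.
\end{cor}
\begin{proof}
In case (2) we have $a=2b+2(g-1)\ge2b-2$, and in case (3) we have $a\ge2b$. So we are in case (1).
\end{proof}

\section{The gap theorem}
Our argument recovers Hu's inequality \cite{Hu} along the way, so we include it in the statement.

\begin{thm}\label{thm: gap}
Let $X$ be a Gorenstein minimal threefold with $a<2b-4$. Then $3\mid b$ and $a\ge\frac43b-2$.
\end{thm}

The main step is the following.

\begin{prop}\label{prop: fibration}
Let $X$ be a Gorenstein minimal threefold with $K_X^3\le2p_g-8$. Then there are a crepant birational morphism $X'\to X_{\rm can}$ and a canonical fibration $X'\to B$ with $K_F^2=1$.
\end{prop}

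\subsection{Set-up for the proof}
Let $X$ be as in the proposition; note that $p_g\ge5$. Choose a resolution $\pi\colon W\to X$ on which
\[H:=\pi^*K_X=M+Z,\]
where $Z$ is the fixed part and $|M|$ defines a morphism $\phi\colon W\to\Sigma\subset\IP^{p_g-1}$ onto the canonical image. Since $H$ and $M$ are nef, $H^3\ge H^2M\ge HM^2\ge M^3$.

As observed in \cite{Kob}, $\Sigma$ cannot be a threefold. Indeed, $M$ would be special on the intersection of two general members of $|M|$, and Clifford's theorem would give $M^3\ge2p_g-6$.

\subsection{Finding a pencil}
\begin{lem}\label{lem: pencil}
After blowing up $W$ further, there is a morphism $W\to B$ with connected fibres onto a smooth curve, whose general fibre $F$ has the following properties.
\begin{enumerate}
\item $H-\frac12(p_g-2)F$ is pseudo-effective.
\item Either $H^2F=1$, or $F$ is covered by irreducible curves $C$ with $HC=1$.
\end{enumerate}
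\end{lem}
\begin{proof}
If $\Sigma$ is a curve, we take the Stein factorisation of $\phi$. Then $M\equiv nF$ with $n\ge p_g-1$, and $2p_g-8\ge nH^2F$ forces $H^2F=1$.

Now let $\Sigma$ be a surface and let $C$ be a connected component of a general fibre of $\phi$. Then $M^2\equiv nC$, where $n$ is $\deg\Sigma\geq p_g-2$ times the number of such components. From $2p_g-8\ge nHC$ we see that the general fibre is connected and that $HC=ZC=1$. So exactly one component $E$ of $Z$ dominates $\Sigma$. It has multiplicity one in $Z$, and $E\to\Sigma$ is birational.

We claim that $E$ is $\pi$-exceptional. Since $K_WC$ is even and $HC=1$, some exceptional prime divisor $E'$ satisfies $E'C>0$. If $E'$ were not contained in $Z$, we would get $0=H^2E'\ge M^2E'>0$. Hence $E'=E$.

Let $\ki$ be the ideal sheaf of $\pi(E)$. All canonical sections of $X$ lie in $\ki\otimes\omega_X$. Away from the other components of $Z$, the morphism $\phi|_E$ is given by their images under the natural map
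\[\pi^*(\ki\otimes\omega_X)\to\ko_E(H-E).\]
On the fibre of $E$ over a point $p\in\pi(E)$, these images span a vector space of dimension at most $\dim\ki\otimes\IC(p)$. If $\pi(E)$ were a point, this would give $p_g\le4$, because $X$ has hypersurface singularities. Thus $\pi(E)$ is a curve. At a general point $p$ of this curve, $\ki$ has two generators. It follows that the components of a general fibre of $E\to\pi(E)$ are mapped birationally onto lines in $\Sigma$.

Let $T$ be a resolution of $E$, and let $T\to B$ be the Stein factorisation of $T\to\pi(E)$, with general fibre $\ell$. The pullback $M_T$ of the hyperplane class of $\Sigma$ satisfies $M_T^2=n$ and $M_T\ell=1$. Hence $M_T-t\ell$ is big for $t<n/2$. After blowing up, $\phi$ factors through the birational morphism $T\to\Sigma$. The composition $W\to T\to B$ has both properties.
\end{proof}

\subsection{Proof of Proposition \ref{prop: fibration}}
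Let $F_1,F_2\subset X$ be the images of two general fibres of $W\to B$. They are numerically equivalent Cartier divisors. We first show that
\begin{equation}\label{eq: no base curve}
K_XF_1F_2=0.
\end{equation}
This number is non-negative. It is also even, because Riemann--Roch on $F_1$ gives
\[\chi(K_X|_{F_1})-\chi(\ko_{F_1})=-\tfrac12K_XF_1^2.\]
Put $t=\frac12(p_g-2)$. Since $K_X$ is nef and $F_1$ moves, the pseudo-effective class $K_X-tF_1$ has non-negative intersection with $K_X^2$ and with $K_XF_1$. If \eqref{eq: no base curve} failed, we would obtain the contradiction
\[K_X^3\ge tK_X^2F_1\ge t^2K_XF_1^2\ge\tfrac12(p_g-2)^2>2p_g-8.\]

Let $X'$ be the normalisation of the image of $W$ in $X_{\rm can}\times B$. Let $G\subset X'$ be a prime divisor which is exceptional over $X_{\rm can}$. It maps onto $\Gamma\times B$ for a curve $\Gamma\subset X_{\rm can}$. Suppose that the centre of $G$ on $X$ is not a divisor. Then it is a curve dominating $\Gamma$, so it has positive canonical degree, and it lies in both $F_1$ and $F_2$. This contradicts \eqref{eq: no base curve}. So $G$ is a divisor on $X$, and its discrepancy over $X_{\rm can}$ is zero.

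Therefore $X'\to X_{\rm can}$ is crepant, and $X'$ has Gorenstein canonical singularities. The fibres of $X'\to B$ are finite over $X_{\rm can}$, so this is a canonical fibration. Its general fibre has $K^2=1$ by Lemma~\ref{lem: pencil}(2) and Lemma~\ref{lem: lines}.\qed

\subsection{Proof of Theorem \ref{thm: gap}}
Since $a$ is even, we have $a\le2b-6$. We distinguish three cases according to the Albanese dimension.

If $q=0$, then $b\le p_g-1$, so $a\le2p_g-8$. We conclude by Proposition~\ref{prop: fibration} and Corollary~\ref{cor: degree one}.

If the Albanese image is a curve, we get a canonical fibration $X_{\rm can}\to B$ with $g\ge1$. Lemma~\ref{lem: slope} shows that $K_F^2=1$, and Corollary~\ref{cor: degree one} applies.

Finally assume that the Albanese image has dimension at least two. Pull back multiplication by $n$ on the Albanese variety, and let $X_n$ be a small $\IQ$-factorialisation of the resulting \'etale cover. It is a Gorenstein minimal threefold with invariants $(Na,Nb)$, where $N=n^{2q}$. By generic vanishing \cite{GL}, the bounded function $h^1(X,P)$ on $\mathrm{Pic}^0(X)$ vanishes outside a proper closed subset. Since the $n$-torsion points become equidistributed,
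\[q(X_n)=\sum_{P^{\otimes n}=\ko_X}h^1(X,P)=o(N).\]
Hence $p_g(X_n)\ge Nb-o(N)$, and for large $n$ we have
\[Na\le2Nb-6N\le2p_g(X_n)-8.\]
Proposition~\ref{prop: fibration} and Corollary~\ref{cor: degree one} give $3\mid Nb$ and $Na\ge\frac43Nb-2$. Choosing $n$ prime to $3$ finishes the proof.\qed

\section{Examples}
In this section we prove the existence theorem. A pair $(a,b)$ is called \emph{realised} if it belongs to a smooth minimal threefold.

\begin{thm}\label{thm: existence}
\leavevmode
\begin{enumerate}
\item Every admissible pair with $a\le3b-4$ is realised.
\item There is $\delta>0$ such that all but finitely many admissible pairs with $a\le64b-b^{1-\delta}$ are realised.
\end{enumerate}
\end{thm}
As $a>0$, it will be enough to check in each example that the canonical class is nef; it is then big.

\subsection{Construction principles}
\subsubsection{The base curve}
For each $g\ge0$ we fix a double cover $B\to\IP^1$ of genus $g$, with ramification points $w=w_1,\dots,w_{2g+2}$. Then $2w_i\sim2w$, and $|2w|$ is base-point-free. For a variety over $B$ we now write $F_i$ for the fibre over $w_i$, and $F=F_1$.

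\subsubsection{Weighted bundles}
Given variables $x_i$ with \emph{weights} $d_i$ and \emph{twists} $n_i\ge0$, put
\[\IP=\mathrm{Proj}_B\,\mathrm{Sym}\Bigl(\bigoplus_i\ko_B(n_iw)\,x_i\Bigr).\]
The tautological class $\xi$ is nef, $x_i$ is a section of $d_i\xi-n_iF$, and
\[K_{\IP/B}=-\Bigl(\sum d_i\Bigr)\xi+\Bigl(\sum n_i\Bigr)F.\]

\subsubsection{Double covers}
Let $Y$ be a smooth threefold and let $M\not\equiv0$ be a divisor such that $|2M|$ is base-point-free and $K_Y+M$ is nef. The double cover branched along a general member of $|2M|$ is smooth and connected, has nef canonical class, and satisfies
\[(a/2,\,b)=v(Y,M):=\bigl((K_Y+M)^3,\ \chi(K_Y)+\chi(K_Y+M)\bigr).\]
Accordingly, the \emph{slope} of a vector $(v_1,v_2)$ is $2v_1/v_2$.

If we blow up a point, with exceptional divisor $E$, and replace $M$ by $M-kE$, then $K_Y+M$ is replaced by $K_Y+M-(k-2)E$. For $k\geq3$ the vector $v$ therefore drops by $u_k=\bigl((k-2)^3,\binom k3\bigr)$. We will use
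\begin{equation}\label{eq: steps}
u_3=(1,1),\qquad u_4=(8,4),\qquad u_5=(27,10).
\end{equation}

\subsection{Covering all invariants with $a\le3b-4$}\label{sect: low}
\subsubsection{The sector $a<2b-4$}
An admissible pair in this sector can be written as $a=4d+6(g-1)$, $b=3d+3(g-1)$ with integers $g\ge0$ and $d\ge3$. We use a simple fibration in the sense of \cite{CP}. Take variables $(x_0,x_1,y,z)$ with weights $(1,1,2,5)$ and twists $(d,0,0,0)$. Let $X\subset\IP$ be given by
\[z^2=y^5+x_1^{10}+c\,x_0^{10},\]
where $c\in H^0(B,10dw)$ has simple zeros. Then $X$ misses the singular locus of $\IP$ and is smooth. By adjunction $L=\xi+dF$, so $e=3d$ and $K_X\equiv\xi+(d+2g-2)F$ is nef. The fibres have $K^2=1$ and $p_g=2$, and Proposition~\ref{prop: degree one} gives the required invariants.

\subsubsection{The line $a=2b-4$}
Here the classical double covers of scrolls suffice. Put $n=b-2\ge1$. Let $Y\to\IP^1$ be the $\IP^2$-bundle whose three twists have sum $n$ and are all at least $\lfloor n/3\rfloor$. The divisor $M=4\xi-(n-2)F$ is base-point-free because $4\lfloor n/3\rfloor\ge n-2$. We have $K_Y+M=\xi$, so $v(Y,M)=(n,n+2)$.

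\subsubsection{The sector $2b-2\le a\le3b-4$}
Write $a=2e+6(g-1)$, $b=e+2(g-1)$ with $g\ge0$ and $e\ge4$. Let $e=2m+\epsilon$ with $\epsilon\in\{0,1\}$, so that $m\ge2$. Take variables $(x,y_1,y_2,z_1,z_2)$ with weights $(1,2,2,3,3)$ and twists $(m+\epsilon,2\epsilon,0,3\epsilon,0)$. Define $X\subset\IP$ by
\begin{align*}
z_1^2&=y_1^3+c_0\,x^2y_2^2+c_1\,x^6,\\
z_2^2&=y_2^3+c_2\,y_1^3+c_3\,x^6.
\end{align*}
Here $c_0,\dots,c_3$ are general sections of the base-point-free divisors
\[(2m-4\epsilon)w,\qquad 6mw,\qquad 6\epsilon w,\qquad 6(m+\epsilon)w.\]
The equations have classes $6\xi-6\epsilon F$ and $6\xi$, and $X$ misses the singular locus of $\IP$.

Where $x\ne0$, the threefold $X$ is smooth by Bertini's theorem, as we can vary $c_1$ and $c_3$. Where $x=0$ and $y_1\ne0$ we may normalise $y_1=z_1=1$. There the Cartier divisor $\{x=0\}$ is the smooth surface $z_2^2=y_2^3+c_2$, so $X$ is smooth as well.

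There remains the section $\Gamma=\{x=y_1=z_1=0\}$. Near $\Gamma$ we normalise $z_2=y_2$ and solve the second equation for $y_2$. Then $X$ is the hypersurface
\[z_1^2=y_1^3+x^2u,\qquad u\equiv c_0\mod(y_1^3,x^4).\]
It has multiplicity two along $\Gamma$, so the blow-up $\tilde X\to X$ of $\Gamma$ is crepant. The exceptional divisor is covered by the two charts
\[z^2=xy^3+u\qquad\text{and}\qquad z^2=y+x^2u,\]
in which it is given by $x=0$ and by $y=0$ respectively. In the first chart it is the smooth surface $z^2=c_0$. In the second chart the derivative of the equation with respect to $y$ does not vanish on it. Thus $\tilde X$ is smooth.

It follows that $X\to B$ is a canonical fibration. Its fibres are complete intersections of two sextics in $\IP(1,2,2,3,3)$, so they have $K^2=p_g=1$. We have $L=\xi+mF$ and $\ke=\ko_B((2m+\epsilon)w)$, and $K_X\equiv\xi+(m+2g-2)F$ is nef. By Proposition~\ref{prop: degree one} the threefold $\tilde X$ realises $(a,b)$.

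This proves Theorem~\ref{thm: existence}(1).

\subsection{Intermediate slopes}
\begin{prop}\label{prop: middle}
All but finitely many pairs with $a$ even and $\frac{29}{10}b\le a\le13b$ are realised.
\end{prop}
\begin{proof}
Let $g\ge1$ and $j\ge0$. Denote by $h$ the class of $B\times\{\mathrm{pt}\}$ in $B\times\IP^1$, and let
\[Y=\IP\bigl(\ko\oplus\ko(2h+jF)\bigr)\to B\times\IP^1,\]
with tautological class $\xi$. There are disjoint sections $S_\infty\in|\xi|$ and $S_0\in|\xi-2h-jF|$. The system $|2\xi|$ is base-point-free, and $K_{Y/B}=-2\xi+jF$.

Fix $h_0\in|h|$ and $0\le r\le2g+2$. Let $\tilde Y$ be the blow-up of the points $S_\infty\cap h_0\cap F_i$ for $i=1,\dots,r$, and let $E$ be the total exceptional divisor. The system $|2\xi+2rF|$ on $Y$ contains
\[2S_\infty+|2rF|,\qquad 2S_0+2h_0+|2h+2(j+r)F|,\qquad 2\sum_{i\le r}F_i+|2\xi|.\]
The common base locus of these three subsystems consists of the chosen points. At each of them the base ideal is generated by the squares of three local coordinates. So for $N=\xi+rF-E$ the system $|2N|$ is base-point-free on $\tilde Y$.

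For integers $k\ge1$, $l\ge0$ and $y\ge3r$ put $M=(k+2)\xi+lh+yF-3E$. Then
\begin{align*}
M&=3N+(k-1)\xi+lh+(y-3r)F,\\
K_{\tilde Y}+M&\equiv N+(k-1)\xi+lh+(j+y-r+2g-2)F.
\end{align*}
Thus $|2M|$ is base-point-free and $K_{\tilde Y}+M$ is nef. To compute the invariants we use $\xi^2=\xi(2h+jF)$ and $\xi hF=1$, and the fact that $k\xi+lh$ has direct image $\bigoplus_{i=0}^k\ko_B(ijw)^{\oplus(2i+l+1)}$ on $B$. We need three cases:
\[
\begin{array}{c|c|l|c}
(k,l)&j&v(\tilde Y,M)+r\,(1,1)&\text{slopes}\\ \hline
(1,0)&\text{any}&j\,(10,7)+(g-1)(12,5)+y\,(6,4)&(20/7,\ 24/5)\\
(1,2)&0&y\,(18,8)+(g-1)(36,9)&(9/2,\ 8)\\
(3,1)&0&y\,(72,20)+(g-1)(144,21)&(36/5,\ 96/7)
\end{array}
\]
Fix a row, and let $u,u'$ be its first two vectors; the last column lists their slopes. The differences of the coordinates of $u$ and of $u'$ are coprime: they are $3,7$, respectively $10,27$ and $52,123$. Hence $(1,1)$ generates the finite group $\IZ^2/\langle u,u'\rangle$. Let $\Delta$ be its order. In the first row we fix $y=3\Delta$.

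Given $(a/2,b)$, we can now choose $0\le r<\Delta$ such that the equation $v(\tilde Y,M)=(a/2,b)$ has an integral solution for the coefficients of $u$ and $u'$. If $a/b$ stays in a compact subset of the open interval in the last column, both coefficients tend to infinity with $b$. So for large $b$ all conditions imposed on $g$, $j$ and $y$ hold. The three open intervals cover $[\frac{29}{10},13]$.
\end{proof}

\subsection{Approaching the Miyaoka--Yau line}
\subsubsection{A ball quotient and its covers}
There are torsion-free cocompact arithmetic lattices in $\mathrm{PU}(3,1)$ with positive first Betti number \cite{Kaz}. By a theorem of Eyssidieux, the corresponding ball quotient has a finite \'etale cover $Y_0$ whose Albanese map $Y_0\to A$ is an immersion; see \cite{Eys} and \cite[Thm.~24]{LP}. From now on we put $q=\dim A$.

Let $Y$ be the normalisation of the image of $Y_0$. The map $Y_0\to Y$ is finite, surjective and unramified onto a normal variety, hence \'etale. So $Y$ is a smooth ball quotient: $K_Y$ is ample, $c_2\equiv\frac38K_Y^2$ and $K_Y^3=64\chi(K_Y)$. The morphism $\alpha\colon Y\to A$ is a generically injective immersion and is surjective on fundamental groups.

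Fix a symmetric very ample divisor $\Theta$ on $A$ and put $\theta=\alpha^*\Theta$. For $n\ge1$ consider the connected \'etale cover
\[Y_n=\{(y,z)\in Y\times A\mid\alpha(y)=nz\}\]
of $Y$, of degree $n^{2q}$. Let $\theta_n$ be the pullback of $\Theta$ by the second projection $\alpha_n\colon Y_n\to A$. The pullback of $\theta$ to $Y_n$ is $n^2\theta_n$. By Riemann--Roch,
\begin{equation}\label{eq: scaling}
v(Y_n,t\theta_n)=n^{2q}\,v(t/n^2),
\end{equation}
where
\[v(x)=\Bigl((K_Y+x\theta)^3,\ 2\chi(K_Y)+\tfrac x{12}\theta(K_Y^2+c_2)+\tfrac{x^2}4K_Y\theta^2+\tfrac{x^3}6\theta^3\Bigr).\]
Both entries are polynomials with positive coefficients. The slope $\rho(x)$ of $v(x)$ satisfies $\rho(0)=64$ and $\rho(x)\to12$ as $x\to\infty$.

\subsubsection{Imposing singular points}
To reach the lattice points between the vectors \eqref{eq: scaling} we need many points at which the multiplicity of the branch divisor can be chosen independently.

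\begin{lem}\label{lem: points}
Let $m$ be a divisor of $n$ and let $t\ge12(q+1)m^2$. Let $r_3,r_4,r_5\ge0$ be integers whose sum is at most $m^{2q}$. Then there is a smooth threefold of maximal Albanese dimension with nef canonical class and
\[(a/2,b)=n^{2q}v(t/n^2)-r_3u_3-r_4u_4-r_5u_5.\]
\end{lem}
\begin{proof}
Choose $y_0\in Y$ with $\alpha^{-1}(\alpha(y_0))=\{y_0\}$, and $z_0\in A$ with $\frac nmz_0=\alpha(y_0)$. Let $P\subset A$ be the set of the $m^{2q}$ points $z$ with $mz=z_0$. The fibre of $\alpha_n$ over each $z\in P$ is the single reduced point $(y_0,z)$.

The sheaf $\ki_P(m^2\Theta)$ is the pullback of $\ki_{z_0}(\Theta)$ under multiplication by $m$, so it is globally generated. Put $c=(q+1)m^2$. On the blow-up $\tilde A$ of $P$, with exceptional divisor $D$, we have
\[c\Theta-D=K_{\tilde A}+q(m^2\Theta-D)+m^2\Theta.\]
By Kawamata--Viehweg vanishing $H^1(A,\ki_P(c\Theta))=0$, so sections of $c\Theta$ take arbitrary values on $P$. Since $\ki_P(c\Theta)$ is globally generated, so is $\ki_{P'}(c\Theta)$ for every subset $P'\subset P$.

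Choose disjoint subsets $P_3,P_4,P_5\subset P$ with $r_3,r_4,r_5$ elements. Let $\tilde Y$ be the blow-up of their preimages in $Y_n$, with exceptional divisors $E_3,E_4,E_5$. Each of the systems $|c\theta_n-E_k|$ is base-point-free. As $t\ge12c$, the divisor $M=t\theta_n-3E_3-4E_4-5E_5$ is base-point-free, and
\[K_{\tilde Y}+M=K_{Y_n}+t\theta_n-E_3-2E_4-3E_5\]
is nef. The associated double cover has the required properties.
\end{proof}

\subsubsection{Filling the sector}
\begin{prop}\label{prop: high}
Let $\delta=1/(5q(q+1))$ and $\lambda>12$. All but finitely many pairs with $a$ even, $b>0$ and $\lambda b\le a\le64b-b^{1-\delta}$ are realised by threefolds of maximal Albanese dimension.
\end{prop}
\begin{proof}
Fix $\lambda'\in(12,\lambda)$ and $x_1>0$ with $\rho(x_1)<\lambda'$. All estimates below are for $b\to\infty$ and are uniform in $a$. Put
\[s=\lceil b^\delta\rceil,\qquad R=b^{1-(2q+1)\delta},\qquad T=(a/2,b)+R\,(u_3+u_4).\]
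The vector $u_3+u_4=(9,5)$ has slope less than $12$, and $R=o(b)$. So for large $b$ the slope of $T$ lies in $[\lambda',64-b^{-\delta}]$. By the intermediate value theorem there are real numbers $x\in(0,x_1]$ and $\nu>0$ with
\[T=\nu^{2q}v(x).\]
Here $\nu\asymp b^{1/(2q)}$. Since $\rho$ is Lipschitz on $[0,x_1]$ and $\rho(0)=64$, we also have $x\ge\gamma b^{-\delta}$ for a constant $\gamma>0$.

Now put $m=\lceil\nu/s\rceil$, $n=sm$ and $t=\lceil xn^2\rceil$. Then $n=\nu+O(s)$ and $t/n^2=x+O(\nu^{-2})$. Hence
\[n^{2q}v(t/n^2)-T=O(bs/\nu)=O\bigl(b^{1+\delta-1/(2q)}\bigr)=o(R),\]
because $(2q+2)\delta<1/(2q)$. Thus the integral vector
\[U=n^{2q}v(t/n^2)-(a/2,b)\]
equals $R(u_3+u_4)+o(R)$.

By \eqref{eq: steps}, the lattice spanned by $u_3$ and $u_4$ consists of the vectors whose coordinates are congruent modulo $4$, while the coordinates of $u_5$ differ by $17$. So there is $r_5\in\{0,1,2,3\}$ such that $U=r_3u_3+r_4u_4+r_5u_5$ with integers $r_3$ and $r_4$. Both are equal to $R+o(R)$, so they are positive for large $b$. Finally,
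\[m^{2q}\asymp b^{1-2q\delta}=b^\delta R\qquad\text{and}\qquad t\ge xs^2m^2\ge\gamma b^\delta m^2.\]
For large $b$ the hypotheses of Lemma~\ref{lem: points} are therefore satisfied, and the lemma realises $(a,b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: existence}]
Part (1) was proved in Section~\ref{sect: low}. For $b\ge40$ it covers all admissible pairs with $a\le\frac{29}{10}b$. Part (2) now follows from Proposition~\ref{prop: middle} and from Proposition~\ref{prop: high} with $\lambda=13$.
\end{proof}

\subsection{Consequences and further remarks}\label{sect: consequences}
\begin{cor}
Every rational number in $[\frac43,64]$ is the slope $K_X^3/\chi(\omega_X)$ of a smooth minimal threefold.
\end{cor}
\begin{proof}
Ball quotients have slope $64$. For a smaller slope apply Theorem~\ref{thm: existence} to a large and sufficiently divisible pair.
\end{proof}

\begin{rem}
Minimal threefolds of maximal Albanese dimension satisfy the Severi inequality $a\ge12b$ \cite{Barja,Zhang}. Proposition~\ref{prop: high} shows that, for the smooth ones, this inequality, the Miyaoka--Yau inequality and the parity of $a$ are asymptotically the only restrictions.
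\end{rem}

\begin{rem}
Proposition~\ref{prop: degree one} depends on the Gorenstein hypothesis. A simple fibration over $\IP^1$ with $N$ singular points of type $\frac12(1,1,1)$ has $K^3=\frac43p_g-\frac{10}3+\frac N6$ \cite{CP}.
\end{rem}

\begin{rem}
For Gorenstein stable threefolds the range of invariants is larger. The product of a curve of genus two with the surface $X_{k,l}$ of \cite[Sect.~5.1]{LR} has $(a,b)=(6k,l)$, where $l$ can be as small as $1-k$. So the Miyaoka--Yau inequality fails. We do not know whether the gap theorem holds for Gorenstein stable threefolds.
\end{rem}

\end{document}
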